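\documentclass[11pt]{article}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sm}{\setminus}

\begin{document}

\title{On the chromatic index of dense hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Baranyai's theorem gives the chromatic index of the complete $k$-uniform hypergraph. We determine the chromatic index of every $k$-uniform hypergraph $G$ on $n$ vertices with maximum degree at least $\eps n^{k-1}$, without assuming regularity or any minimum degree condition. We show that for each $r\ge\Delta(G)$, the vertices can be merged into a bounded number of classes in such a way that $G$ is $r$-edge-colourable if and only if the resulting counting problem has a solution. Consequently, for fixed $k$ and $\eps$, the chromatic index can be computed exactly in polynomial time. Our methods also prove a conjecture of Cheng, Glock and Lane on $1$-factorizations of $k$-partite hypergraphs.
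\end{abstract}

\section{Introduction}
The \emph{chromatic index} $\chi'(G)$ of a hypergraph $G$ is the least number of matchings into which its edges can be partitioned. It is at least the maximum vertex degree $\Delta(G)$. For graphs, Vizing's theorem leaves only the values $\Delta(G)$ and $\Delta(G)+1$, but Holyer~\cite{holyer} showed that deciding between them is NP-complete. One therefore looks for large classes in which the obstructions to edge-colouring can be described completely. In this paper, we give such a description for dense uniform hypergraphs.

For dense graphs, this problem has a long history. The overfull conjecture of Chetwynd and Hilton~\cite{CH} asserts that if $\Delta(G)>n/3$, then the only obstruction to $\chi'(G)=\Delta(G)$ is an odd set of vertices spanning too many edges. Large regular graphs of even order and degree at least about $n/2$ were treated by Perkovi\'c and Reed~\cite{PR} and by Csaba, K\"uhn, Lo, Osthus and Treglown~\cite{CKLOT}. For recent progress on the general conjecture and its algorithmic consequences, see Chen, McDonald and Shan~\cite{CMS} and Chen, Folz and Shan~\cite{CFS}.

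A \emph{$k$-graph} is a hypergraph whose edges are distinct sets of size $k$. If an $n$-vertex $k$-graph has $\Delta(G)\ge\eps n^{k-1}$, then $\chi'(G)=(1+o(1))\Delta(G)$ by a theorem of Pippenger and Spencer~\cite{PS}. Exact results are much rarer. Baranyai~\cite{baranyai} determined the chromatic index of the complete $k$-graph. In particular, if $k\mid n$, then it has a \emph{$1$-factorization}, that is, a decomposition into perfect matchings. Cheng, Glock and Lane~\cite{CGL} recently proved the same for large vertex-regular $k$-graphs with minimum $(k-1)$-degree at least $(\frac12+o(1))n$. Other recent work concerns the chromatic index of random $3$-graphs~\cite{CFSS}, a resolvability criterion for regular hypergraphs~\cite{resolutions}, and decompositions into Hamilton cycles and cycle factors~\cite{hamilton,oberwolfach}.

Below density $\frac12$, arithmetic obstructions appear. For a single perfect matching, these \emph{divisibility barriers} were studied by Keevash and Mycroft~\cite{KM}. Building on this, Keevash, Knox and Mycroft~\cite{KKM} and Han~\cite{han} showed that the existence of a perfect matching can be decided in polynomial time if the minimum $(k-1)$-degree is at least $n/k$. For $k\ge3$, that problem becomes NP-complete when $1/k$ is replaced by any smaller constant~\cite{szymanska}.

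We show that edge-colouring has a complete solution at \emph{every} positive density. To state it, we use the idea of amalgamating vertices, which goes back to Hilton~\cite{hilton} and was developed for hypergraphs by Bahmanian~\cite{bahmanian}. Given a partition $\cP$ of $V(G)$, an \emph{outline $r$-colouring of $(G,\cP)$} is a map $\phi\colon E(G)\to[r]$ such that
\[
\sum_{e\colon\phi(e)=c}|e\cap U|\le|U|\qquad\text{for all }U\in\cP\text{ and }c\in[r].
\]
Every proper edge-colouring is an outline colouring. Whether an outline colouring exists depends only on the sizes of the parts and the number of edges with each intersection pattern. The familiar obstructions are visible with two parts: a set $U$ spanning more than $r\lfloor|U|/k\rfloor$ edges, or a set $U$ of odd size whose vertices have degree $r$ and which meets every edge in an even number of vertices. Our main result says that a bounded number of parts always suffices.

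\begin{theorem}\label{thm:main}
For all $k\ge2$ and $\eps>0$ there is an $M$ such that the following holds. Let $G$ be a $k$-graph on $n$ vertices and let $r\ge\max\{\Delta(G),\eps n^{k-1}\}$ be an integer. Then there is a partition $\cP$ of $V(G)$ into at most $M$ parts such that $\chi'(G)\le r$ if and only if $(G,\cP)$ has an outline $r$-colouring. Moreover, $\cP$ can be found in polynomial time.
\end{theorem}

\begin{cor}\label{cor:algorithm}
For all $k\ge2$ and $\eps>0$, there is a deterministic polynomial-time algorithm which computes $\chi'(G)$ for every $n$-vertex $k$-graph $G$ with $\Delta(G)\ge\eps n^{k-1}$.
\end{cor}

One of our main lemmas also proves the $k$-partite conjecture from~\cite[Section~10]{CGL}. The conjecture assumes that the partite $(k-1)$-degree is at least $(\frac12+\delta)n$, whereas we only need the bound on the vertex degree which this implies.

\begin{cor}\label{cor:partite}
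Let $k\ge2$ and $\delta>0$, and let $n$ be sufficiently large. Every $r$-regular $k$-partite $k$-graph with parts of size $n$ and $r\ge(\frac12+\delta)n^{k-1}$ has a $1$-factorization.
\end{cor}

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation and definitions}
The \emph{link} of a vertex $v$ in a $k$-graph $G$ is the family of $(k-1)$-sets $S$ for which $S\cup\{v\}$ is an edge. Its size is $d_G(v)$, and $d_{G,W}(v)$ counts its members contained in $W$. Constants in a hierarchy $\alpha\ll\beta$ are chosen from right to left. We abbreviate `with probability $1-o(1)$' to w.h.p., and omit rounding where it is immaterial.

Given a partition $V_1,\dots,V_m$ of the vertex set, the \emph{index vector} of a set $S$ is $\ii(S):=(|S\cap V_j|)_{j\in[m]}$. Until the end of Section~\ref{sec:absorb}, we fix $k$, $m$ and a non-empty set $I\subseteq\mathbb N_0^m$ of vectors with coordinate sum $k$. Vertex sets come with a partition into $m$ parts, which their subsets inherit. We write $\Lambda$ for the lattice generated by $I$ and $\Lambda_{\mathbb R}$ for its real span. An \emph{$I$-set} is a set with index vector in $I$. In these sections $\gamma\ll1/k,1/m$, and implicit constants may depend on $\gamma$. A subscript, as in $O_\rho$, allows them to depend also on that constant and on all larger constants in the hierarchy.

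Let $u\ne v$ be vertices of $G$. A \emph{$u$--$v$ switcher} consists of distinct vertices $u=x_0,x_1,x_2,x_3,x_4=v$ and disjoint $(k-1)$-sets $S_1,\dots,S_4$ avoiding them, such that all sets $S_j\cup\{x_{j-1}\}$ and $S_j\cup\{x_j\}$ are edges. Its \emph{interior} consists of its $4k-1$ vertices other than $u,v$. Its edges form two matchings, one covering the interior and $u$, and the other covering the interior and $v$.

\begin{definition}
A $k$-graph on $n$ vertices is \emph{$\gamma$-robust} if
\begin{enumerate}[label=(R\arabic*),nosep]
\item all edges are $I$-sets, and each vector in $I$ is the index vector of at least $\gamma n^k$ edges;
\item each part has at least $\gamma n$ vertices, and for any distinct $u,v$ in the same part there are at least $\gamma n^{4k-1}$ $u$--$v$ switchers.
\end{enumerate}
\end{definition}

No edge of a switcher contains both $u$ and $v$. Hence deleting at most $\delta n$ vertices and a subgraph of maximum degree at most $\delta n^{k-1}$ from a $\gamma$-robust $k$-graph leaves it $(\gamma-O(\delta))$-robust. We use this without further comment.

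A \emph{system} $\cS=(G,(V_c)_{c\in C})$ consists of a $k$-graph $G$ on a set $V$ and a set $V_c\subseteq V$ for each \emph{colour} $c\in C$. Its \emph{slots} are the pairs $(v,c)$ with $v\in V_c$, and $s(v)$ is the number of slots at $v$. We view a system as a set of edges and slots, and form subsystems, unions and differences accordingly. We write $\cS[W,C']:=(G[W],(V_c\cap W)_{c\in C'})$.

An edge $e$ may be given colour $c$ only if $e\subseteq V_c$, and doing so \emph{uses} the slots in $e\times\{c\}$. A \emph{partial colouring} colours some edges and uses no slot twice. Its \emph{remainder} consists of the uncoloured edges and unused slots. A \emph{factorization} is a partial colouring with empty remainder.

\begin{definition}
A system on $n$ vertices is
\begin{itemize}[nosep]
\item \emph{divisible} if $d_G(v)=s(v)$ for all $v$ and $\ii(V_c)\in\Lambda$ for all $c$;
\item \emph{$\xi$-balanced} if $|d_G(v)-s(v)|\le\xi n^{k-1}$ for all $v$ and every $\ii(V_c)$ is within distance $\xi n$ of $\Lambda_{\mathbb R}$;
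\item \emph{$(\gamma,\delta)$-dense} if $G$ is $\gamma$-robust, $|C|\ge\gamma n^{k-1}$, and $|V_c|\ge(1-\delta)n$ and $s(v)\ge(1-\delta)|C|$ for all $c$ and $v$.
\end{itemize}
A subsystem is \emph{$\rho$-close} to it if it omits at most $\rho n^{k-1}$ edges and at most $\rho n^{k-1}$ slots at each vertex, and at most $\rho n$ slots of each colour.
\end{definition}

If all edges are $I$-sets, then the remainder of any partial colouring of a divisible system is divisible.

\subsection{Required theorems}
We use the inequalities of Chernoff, Azuma and McDiarmid, including their versions for uniformly random subsets of a given size (see~\cite{JLR,mcdiarmid}). We also need the following form of the nibble.

\begin{theorem}[Ehard, Glock, Joos~{\cite[Theorem~1.2]{EGJ}}]\label{thm:egj}
Let $q\ge2$, $\delta\in(0,1)$ and $\eps:=\delta/(50q^2)$, and let $\Delta$ be sufficiently large. Let $\cH$ be a $q$-graph with maximum degree at most $\Delta$ and at most $\exp(\Delta^{\eps^2})$ edges, in which any two vertices lie in at most $\Delta^{1-\delta}$ edges. Suppose we are given at most $\exp(\Delta^{\eps^2})$ functions $\omega\colon E(\cH)\to\mathbb R_{\ge0}$, each with $\omega(E(\cH))\ge\Delta^{1+\delta}\max_e\omega(e)$. Then there is a matching $\mathcal M$ with $\omega(\mathcal M)=(1\pm\Delta^{-\eps})\omega(E(\cH))/\Delta$ for each of them.
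\end{theorem}

Given weights $x$ on the edges of a hypergraph, the \emph{load} $x(v)$ of a vertex is the total weight of the edges containing it.

\begin{cor}\label{cor:nibble}
Fix $q\ge2$. Let $\cH$ be a $q$-graph on $n^{O(1)}$ vertices with non-negative edge weights $x$. Suppose that all loads are at most $1$, and that the edges through any two vertices have total weight at most $n^{-1/2}$. Given $n^{O(1)}$ vertex sets $A$, there is a matching which leaves at most $\sum_{v\in A}(1-x(v))+o(|A|)+\sqrt n$ vertices of each $A$ uncovered.
\end{cor}
\begin{proof}
We may ignore sets of total load less than $\sqrt n$. Keep each edge $e$ independently with probability $x(e)\sqrt n$. W.h.p.\ all degrees are at most $(1+o(1))\sqrt n$, any two vertices lie in at most $\log^2n$ edges, and each function $\omega_A(e):=|e\cap A|$ has total $(1\pm o(1))\sqrt n\sum_{v\in A}x(v)$. Apply Theorem~\ref{thm:egj} with $\delta=1/2$.
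\end{proof}

\section{Proof outline and main lemmas}\label{sec:outline}
The proof has two halves. The first shows that divisibility is the only obstruction for dense systems.

\begin{lemma}[Factorization lemma]\label{lem:factor}
Let $1/n\ll\delta\ll\gamma$. Every divisible $(\gamma,\delta)$-dense system on $n$ vertices has a factorization.
\end{lemma}

As in~\cite{CGL}, we use iterative absorption~\cite{BKLO,GKLO}, with a vortex, a cover-down lemma and a final absorber built from `fake edges'. Our vortex shrinks the vertex set and the colour set together. Switchers take the place of the minimum degree condition, and each colour has its own vertex set and its own lattice condition. The following lemma performs one step of the iteration.

\begin{lemma}[Cover-down lemma]\label{lem:cover}
Let $1/n\ll\xi\ll\rho\ll\mu\ll\delta\ll\gamma$. Let $\cS=(G,(V_c)_{c\in C})$ be a system on $n$ vertices, let $W$ be a set of $\lfloor\mu n\rfloor$ vertices, and let $C'\subseteq C$. Suppose that
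\begin{enumerate}[label=\rm(C\arabic*),nosep]
\item $\cS$ and $\cS[W,C']$ are $(\gamma,\delta)$-dense and $\xi$-balanced;
\item $d_{G,W}(v)\ge\gamma|W|^{k-1}$ for all $v$, and $|W\sm V_c|\le\delta|W|$ for all $c\in C$;
\item $d_G(v)=s(v)$ for all $v\notin W$, and $\ii(V_c)\in\Lambda$ for all $c\notin C'$.
\end{enumerate}
Then $\cS$ has a partial colouring whose remainder is a $6\rho$-close subsystem of $\cS[W,C']$.
\end{lemma}

The iteration ends with a remainder of bounded size. Call a system \emph{absorbable} if every vertex has equally many edges and slots, and the vertex set of every colour is a disjoint union of $I$-sets.

\begin{lemma}[Absorption lemma]\label{lem:absorb}
Let $1/n\ll1/L'\ll1/L,\delta$ and $\delta\ll\gamma$. Let $\cS$ be a $(\gamma,\delta)$-dense system on $n$ vertices with colour set $C$. Let $W'\subseteq W$ be vertex sets and $C''\subseteq C'$ colour sets with $|W|\le\delta n$, $|C'|\le\delta|C|$ and $|W'|,|C''|\le L$. Then there is a subsystem $\cA$ of $\cS-\cS[W,C']$ with at most $L'$ edges and slots such that $\cA\cup\cT$ has a factorization for every absorbable subsystem $\cT$ of $\cS[W',C'']$, including the empty one.
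\end{lemma}

The second half reduces an arbitrary $k$-graph to Lemma~\ref{lem:factor}. After making $G$ regular by adding edges of size one, we find a partition for which all but a small proportion of the edges behave robustly. The other edges are \emph{special}. We must colour them so that the set left uncovered by each colour has its index vector in the right lattice.

We group the special edges by index vector. A group with many more than $r$ edges can be shared among the colours in any nearly equal way, so it effectively enlarges the lattice. This leaves $O(r)$ \emph{light} edges, and the outline colouring tells us how to distribute them. However, it may put intersecting light edges into the same colour, and the lattice conditions may leave little freedom to move them. The next lemma shows that it is enough to rule out intersections at a bounded number of vertices. These vertices become singleton parts of $\cP$.

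\begin{lemma}[Kernel lemma]\label{lem:kernel}
For all $k,K,T$ there is an $M_0$ with the following property. Let $H$ be a multi-hypergraph with edges of size at most $k$, each having one of $T$ types. Then one can find in polynomial time a set $S$ of at most $M_0$ vertices such that the following holds. Suppose that $E(H)$ is coloured with at most $K$ edges of each colour, and no two edges of the same colour meet in $S$. Then there is a proper edge-colouring with the same number of edges of each type in each colour.
\end{lemma}

\subsection{Layout and organization}
Section~\ref{sec:frac} contains three consequences of robustness. We construct the vortex in Section~\ref{sec:vortex} and prove Lemma~\ref{lem:cover} in Section~\ref{sec:cover}. In Section~\ref{sec:absorb} we prove Lemma~\ref{lem:absorb} and deduce Lemma~\ref{lem:factor} and Corollary~\ref{cor:partite}. Lemma~\ref{lem:kernel} is proved in Section~\ref{sec:kernel}, and Theorem~\ref{thm:main} and Corollary~\ref{cor:algorithm} in Section~\ref{sec:main}. Section~\ref{sec:conclusion} lists open problems.

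\section{Fractional factorizations and perfect matchings}\label{sec:frac}
For $f\colon V\to\mathbb R$, let $\ii(f)$ be the vector of its sums over the parts.

\begin{lemma}\label{lem:correct}
Let $G$ be $\gamma$-robust on $n$ vertices, and let $f\colon V(G)\to[-\eta,\eta]$ satisfy $\ii(f)\in\Lambda_{\mathbb R}$. Then there are real edge weights of absolute value $O(\eta/n^{k-1})$ such that every vertex $v$ has load $f(v)$.
\end{lemma}
\begin{proof}
Write $\ii(f)=\sum_{a\in I}\lambda_aa$ with $\lambda_a=O(\eta n)$, and spread $\lambda_a$ evenly over the edges with index vector $a$. Subtracting the resulting loads from $f$ leaves a function $f'=O(\eta)$ which sums to zero on every part. Thus
\[
f'=\sum_{j\in[m]}\ \sum_{u,v\in V_j}\frac{f'(u)}{|V_j|}(\mathbf 1_u-\mathbf 1_v).
\]
Giving weights $1$ and $-1$ to the two matchings of a $u$--$v$ switcher produces the loads $\mathbf 1_u-\mathbf 1_v$. We realize each term with $u\ne v$ by averaging over all $u$--$v$ switchers. Each switcher then has coefficient $O(\eta n^{-4k})$, and each edge lies in $O(n^{3k+1})$ switchers altogether.
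\end{proof}

The next lemma plays the role of regularity boosting in~\cite{GKLO}. Consider weights $w(e,c)$ on the pairs with $e\subseteq V_c$, and set $w(e,c)=0$ for other pairs. The load of an edge $e$ is $\sum_cw(e,c)$, and the load of a slot $(v,c)$ is $\sum_{e\ni v}w(e,c)$.

\begin{lemma}\label{lem:frac}
Let $1/n\ll\xi\ll\delta\ll\gamma$. Every $\xi$-balanced $(\gamma,\delta)$-dense system on $n$ vertices has weights $w(e,c)=(1\pm O(\delta))/|C|$, for $e\subseteq V_c$, such that all edges and slots have load $1\pm O(\xi)$.
\end{lemma}
\begin{proof}
Let $r:=|C|=\Theta(n^{k-1})$. Write the loads as $1-z(e)$ and $1-f_c(v)$, and call $z$ and $f_c$ the errors. For any weights,
\begin{equation}\label{eq:errors}
\sum_{e\ni v}z(e)-\sum_{c\colon v\in V_c}f_c(v)=d_G(v)-s(v)=O(\xi r).
\end{equation}
We start with all weights equal to $1/r$, so that all errors are $O(\delta)$.

Suppose that all errors have absolute value at most $\eta\ge\xi$. Each $\ii(f_c)$ is within $\xi n$ of $\Lambda_{\mathbb R}$, so we can move it into $\Lambda_{\mathbb R}$ by changing $f_c$ by $O(\xi)$ at each vertex. Applying Lemma~\ref{lem:correct} in each $G[V_c]$ therefore reduces all slot errors to $O(\xi)$, and changes each weight by $O(\eta/r)$. Now $z=O(\eta)$, and $\sum_{e\ni v}z(e)=O(\xi r)$ for all $v$ by~\eqref{eq:errors}.

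Next add $z(e)/r$ to $w(e,c)$ whenever $e\subseteq V_c$. Each edge lies in all but $k\delta r$ of the sets $V_c$, and for each slot $(v,c)$ all but $O(\delta r)$ edges at $v$ lie in $V_c$. So all errors are now $O(\delta\eta+\xi)$. We can thus halve $\eta$ repeatedly until it is $O(\xi)$, changing each weight by $O(\delta/r)$ in total.
\end{proof}

The last lemma of this section is a standard application of lattice-based absorption~\cite{RRS,han}.

\begin{lemma}\label{lem:pm}
Let $1/n\ll\delta\ll\gamma$. Let $G$ be a $\gamma$-robust $k$-graph on $n$ vertices whose degrees differ by at most $\delta n^{k-1}$. If $\ii(V(G))\in\Lambda$, then $G$ has $\delta n^{k-1}$ edge-disjoint perfect matchings.
\end{lemma}
\begin{proof}
Removing this many perfect matchings preserves the hypotheses with $\gamma/2$ in place of $\gamma$, so it suffices to find one. Let $\delta\ll\alpha\ll\gamma$. For an $I$-set $Z$, take a disjoint edge $e$ with $\ii(e)=\ii(Z)$, pair the vertices of $Z$ and $e$ within parts, and join the pairs by disjoint switchers. The union $A$ of $e$ and the interiors is an \emph{absorber for $Z$}: both $G[A]$ and $G[A\cup Z]$ have perfect matchings. Every $I$-set has $\Omega(n^{4k^2})$ absorbers, each of size $4k^2$.

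Select each absorber with probability $\alpha n^{1-4k^2}$, and discard those which meet another selected absorber. With positive probability we obtain $O(\alpha n)$ disjoint absorbers, including at least $\alpha^2n$ for each $I$-set. Disjointly from them, choose a matching $M_0$ with $\alpha n$ edges of each index vector in $I$.

The remaining vertex set has index vector in $\Lambda$, and induces a $(\gamma/2)$-robust $k$-graph whose degrees differ by $O(\alpha n^{k-1})$. By Lemma~\ref{lem:correct}, a uniform weighting of it can be corrected to positive weights $O(n^{1-k})$ with all loads $1$. By Corollary~\ref{cor:nibble}, a matching covers all of it apart from a set $Y$ of size $o(n)$. As $\ii(Y)\in\Lambda$, we have $\ii(Y)=\sum_{a\in I}\lambda_aa$ with integers $\lambda_a=o(n)$. For each negative $\lambda_a$, remove $|\lambda_a|$ edges with index vector $a$ from $M_0$ and add their vertices to $Y$. Then $Y$ splits into $o(n)$ $I$-sets, which we cover using distinct absorbers.
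\end{proof}

\section{Vortex lemma}\label{sec:vortex}
\begin{lemma}[Vortex lemma]\label{lem:vortex}
Let $1/n\ll1/n_*\ll\xi\ll\mu\ll\delta\ll\gamma$, and let $\cS=(G,(V_c)_{c\in C})$ be a divisible $(\gamma,\delta)$-dense system on an $n$-set $V$. Then there are sets $V=W_0\supseteq\dots\supseteq W_\ell$ and $C=C_0\supseteq\dots\supseteq C_\ell$ such that $n_i:=|W_i|$ satisfies $n_i=\lfloor\mu n_{i-1}\rfloor$ and $n_*\le n_\ell\le2n_*/\mu$, and for all $i\in[\ell]$:
\begin{enumerate}[label=\rm(V\arabic*),nosep]
\item $\cS[W_i,C_i]$ is $(\gamma/2,2\delta)$-dense and $(\xi/2)$-balanced, and $|C_i|\le2n_i^{k-1}$;
\item $d_{G,W_i}(v)\ge\gamma n_i^{k-1}/2$ for all $v\in W_{i-1}$, and $|W_i\sm V_c|\le2\delta n_i$ for all $c\in C_{i-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\ell$ be maximal with $n_\ell\ge n_*$. Choose both chains independently and uniformly at random, with $|C_i|=\lfloor(n_i/n)^{k-1}|C|\rfloor$. Each requirement at level $i$ concerns a count of vertices, edges, slots or switchers, and refers to at most two vertices of $W_{i-1}$ or one colour of $C_{i-1}$. Condition on these vertices or this colour belonging to the relevant sets. The expected counts are then the corresponding counts in $\cS$ scaled by the appropriate power of $n_i/n$, up to lower order terms, and they satisfy the requirement with room to spare. By McDiarmid's inequality, the requirement fails with probability $e^{-\Omega_\xi(n_i)}$. So the expected number of failures is at most $\sum_{i\in[\ell]}n_{i-1}^{O(1)}e^{-\Omega_\xi(n_i)}<1$.
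\end{proof}

\section{Cover-down lemma}\label{sec:cover}
We first reserve some edges and slots at random and colour almost everything else by the nibble. We then finish each vertex outside $W$ by Hall's theorem, and each colour outside $C'$ by Lemma~\ref{lem:pm}. The reservation probabilities are read off from a fractional factorization, so that they respect the linear constraints imposed by $I$.

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Choose $\sigma$ with $\xi\ll\sigma\ll\rho$. Put $N:=n^{k-1}$, $r:=|C|$, $p:=\rho|C'|/r$ and $\tau:=p/2$. By (C1), $\gamma|W|^{k-1}\le|C'|\le2|W|^{k-1}$. Call an edge \emph{pendant} if it has exactly one vertex outside $W$. For $v\notin W$ let $D_v:=\sigma d_{G,W}(v)=\Theta_\mu(\sigma N)$.

\medskip\noindent\emph{Step 1: Reserving edges and slots.}
Apply Lemma~\ref{lem:frac} to $\cS$ to obtain weights $w$. The system $\cS-\cS[W,C']$ is $(\gamma/2,2\delta)$-dense and $2\xi$-balanced, so the same lemma gives weights $w^*$ for it. For $e\not\subseteq W$ define
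\[
x(e,c):=(1-\rho)w^*(e,c)+
\begin{cases}(\rho-\sigma)w(e,c)&\text{if $e$ is pendant,}\\ \rho w(e,c)&\text{otherwise.}\end{cases}
\]
Let $a(v,c)$ and $b(v,c)$ be the contributions to the $w$-load of the slot $(v,c)$ from pendant edges and from edges inside $W$, respectively. Set
\[
q(v,c):=\sigma a(v,c)+\rho b(v,c)+(1-\rho)\mathbf 1_{(v,c)\in W\times C'}.
\]
Set $q(e):=\sigma$ for pendant edges and $q(e):=0$ for other edges. Then every slot or edge $y$, other than an edge inside $W$, has $x$-load $1-q(y)\pm O(\xi)$. By (C1) and (C2),
\[
q(v,c)=\begin{cases}(1\pm O(\delta))D_v/r&\text{if }v\notin W,\\
(1\pm O(\delta))p&\text{if }v\in W,\ c\notin C',\end{cases}
\]
and $1-\rho\le q(v,c)\le1-\rho/2$ for slots in $W\times C'$.

\emph{Reserve} each slot or edge $y$ independently with probability $q(y)$. For $v\notin W$, let $R_v$ be the set of reserved edges at $v$, and $Q_v$ the set of colours $c$ for which $(v,c)$ is reserved. Let $Y_c$ be the set of $v\in W$ for which $(v,c)$ is reserved. Thin $Y_c$ at random to a set $X_c$ which contains each vertex of $V_c\cap W$ independently with probability $\tau$. Say that $e\in R_v$ \emph{fits} $c$ if $e\sm\{v\}\subseteq X_c$.

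Let $\cH$ be the $(k+1)$-graph whose vertices are the unreserved slots and the unreserved edges not inside $W$, and whose edges are the sets $\{e\}\cup(e\times\{c\})$ formed by these vertices. Give such a set the weight $x(e,c)/\prod_y(1-q(y))$, where $y$ runs over its elements.

\begin{claim}
W.h.p.\ the following hold.
\begin{enumerate}[label=\rm(Q\arabic*)]
\item All loads in $\cH$ are $1\pm O_\rho(\xi)$.
\item For distinct $v,v'\notin W$, we have $|R_v|,|Q_v|=(1\pm O(\delta))D_v$ and $|Q_v\cap Q_{v'}|=O(\sigma^2N)$, and $O(\sigma^2N^2/n)$ pairs in $R_v\times R_{v'}$ intersect. Each vertex lies in $O(\sigma N)$ reserved edges, and each colour lies in $O(\sigma n)$ sets $Q_v$.
\item For each edge $e\not\subseteq W$, there are at least $\sigma^{3k}N$ colours $c$ such that $e\times\{c\}$ consists of reserved slots.
\item For $v\notin W$, each edge of $R_v$ fits at least $\tau^{k-1}D_v/2$ colours of $Q_v$, and each colour of $C$ is fitted by at least $\tau^{k-1}D_v/2$ edges of $R_v$. If $A\subseteq R_v$ and $B\subseteq Q_v$ both have size at least $\tau^{k-1}D_v/4$ and one has size at least $D_v/3$, then at least $\tau^{k-1}|A||B|/2$ pairs in $A\times B$ fit.
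\item For $c\notin C'$, we have $|Y_c|=(1\pm O(\delta))p|W|$. For every $Y\subseteq W$ with $|Y\triangle Y_c|\le\sqrt\sigma n$, the $k$-graph $G[Y]$ is $(\gamma/2)$-robust and has degrees $(1\pm O(\delta))p^{k-1}|C'|$. Any two of these sets $Y_c$ share at most $2p^2|W|$ vertices, and each vertex lies in at most $2pr$ of them.
\item Among the slots in $W\times C'$, at most $2\rho|C'|$ at each vertex and at most $2\rho|W|$ of each colour are unreserved.
\end{enumerate}
\end{claim}
\begin{proof}[Proof of Claim]
Apart from the last assertion of (Q4), these follow from concentration of polynomially many counts about their expectations, by the inequalities of Chernoff and McDiarmid. In (Q1), we condition on the element in question being unreserved. In (Q5), we count edges inside $Y_c$, edges from each vertex of $W$ into $Y_c$, and switchers between vertices of $W$ with interior in $Y_c$.

For the last assertion of (Q4), first expose $R_v$ and $Q_v$. W.h.p.\ each edge of $R_v$ and each colour of $Q_v$ lies in $O(\delta D_v)$ pairs $(e,c)\in R_v\times Q_v$ with $e\not\subseteq V_c$. So the expected number of fitting pairs in $A\times B$ is $(1-O(\delta))\tau^{k-1}|A||B|$. This number depends on $O(nN)$ independent choices, each affecting it by at most $n^{k-2}$. The failure probability is therefore $e^{-\Omega_\sigma(nN)}$, while there are only $2^{O(N)}$ pairs $A,B$.
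\end{proof}

Fix an outcome with these properties.

\medskip\noindent\emph{Step 2: The nibble.}
Rescale the weights in $\cH$ so that all loads are at most $1$. The edges through any two vertices of $\cH$ have total weight $O_\rho(1/n)$. By (Q1) and Corollary~\ref{cor:nibble}, there is a partial colouring using only vertices of $\cH$, which misses at most $\sqrt\xi N$ of these edges and slots at each vertex of $G$, and at most $\sqrt\xi n$ of these slots in each colour.

We colour the missed edges greedily using reserved slots, avoiding colours which have already been given to $\xi^{1/4}n$ missed edges. Only $O(\xi^{1/4}N)$ colours are excluded for any edge, so this is possible by (Q3). Next, for each missed slot $(v,c)$ with $v\notin W$, we give colour $c$ to an uncoloured edge of $R_v$ which fits $c$ and whose slots of colour $c$ are unused. Here we avoid vertices of $W$ which already lie in $\xi^{1/4}N$ edges chosen in this way. Only $O(\xi^{1/4}N)$ edges are excluded, so this is possible by (Q4). Together, these two procedures colour $O(\xi^{1/4}N)$ edges at each vertex and $O(\xi^{1/4}n)$ edges with each colour.

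\medskip\noindent\emph{Step 3: Finishing the vertices outside $W$.}
For $v\notin W$, the uncoloured edges at $v$ now lie in $R_v$, and the colours of the unused slots at $v$ lie in $Q_v$. By (C3), there are equally many of each. We process these vertices in turn, stopping if one of the following quantities exceeds $\sigma^{3/2}N$ for an unprocessed vertex $v$:
\begin{enumerate}[label=(\roman*),nosep]
\item for $u\in W$, the number of colours of $Q_v$ used at $u$ during this step;
\item for $c\in C$, the number of edges of $R_v$ meeting an edge given colour $c$ during this step.
\end{enumerate}
When we reach $v$, form the bipartite graph between its remaining edges and colours in which $e$ is joined to $c$ if $e$ fits $c$ and the slots $e\times\{c\}$ are unused. Compared with the graph in (Q4), we have lost $O(\xi^{1/4}N)$ vertices, and $O(\sigma^{3/2}N)$ edges at each surviving vertex.

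This graph has a perfect matching even after up to $\tau^{2k}D_v$ perfect matchings are removed. Otherwise, Hall's theorem gives sets $A,B$ on opposite sides, with no edges between them, whose sizes sum to more than the size of a side. Each has size at least the minimum degree, which exceeds $\tau^{k-1}D_v/4$, and one has size at least $D_v/3$. By (Q4) they originally spanned at least $\tau^{2k-2}D_v^2/24$ edges, which is more than we have removed. We may therefore take $\tau^{2k}D_v$ edge-disjoint perfect matchings, choose one uniformly at random, and colour the edges at $v$ accordingly.

Given the past, each pair $(e,c)$ is chosen with probability $O_\rho(1/(\sigma N))$. By (Q2), the conditional expectations of the increments of (i) and (ii) sum to at most
\[
O_\rho\Big(\sigma N\cdot\frac{\sigma^2N}{\sigma N}\Big)\quad\text{and}\quad O_\rho\Big(\sigma n\cdot\frac{\sigma^2N^2/n}{\sigma N}\Big),
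\]
respectively. Both bounds are $O_\rho(\sigma^2N)$. There are at most $n$ increments, each at most $kn^{k-2}$. By Azuma's inequality, w.h.p.\ we never stop. Then all edges not inside $W$ are coloured and all slots outside $W$ are used.

\medskip\noindent\emph{Step 4: Finishing the colours outside $C'$.}
For $c\notin C'$, let $Y_c'\subseteq W$ be the set of vertices with an unused slot of colour $c$. Then $|Y_c'\triangle Y_c|=O(\sigma n)$, and $\ii(Y'_c)\in\Lambda$ by (C3). Any two of these sets share at most $3p^2|W|$ vertices, and each vertex lies in at most $3pr=3\rho|C'|$ of them.

We process these colours in turn. We stop if, for an unprocessed colour $c$, some vertex lies in more than $\delta(p|W|)^{k-1}$ coloured edges of $G[Y'_c]$. When we reach $c$, the uncoloured part of $G[Y_c']$ has $\delta(p|W|)^{k-1}$ edge-disjoint perfect matchings, by (Q5) and Lemma~\ref{lem:pm} with $\sqrt\delta$ in place of $\delta$. We choose one uniformly at random and give it colour $c$.

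Fix $c$ and $u\in Y'_c$. For another colour $c'$ with $u\in Y'_{c'}$, the conditional probability that its edge at $u$ lies inside $Y'_c$ is $O(p^{k-1}/\delta)$. These probabilities sum to $O(\rho/\delta)(p|W|)^{k-1}$. As $\rho\ll\delta$, Azuma's inequality shows that w.h.p.\ we never stop.

The remainder is now a subsystem of $\cS[W,C']$. We have coloured at most $3\rho|C'|$ edges of $G[W]$ at each vertex. By (Q2) and (Q6), we have used at most $3\rho|C'|$ slots of $W\times C'$ at each vertex and at most $3\rho|W|$ in each colour. So the remainder is $6\rho$-close to $\cS[W,C']$.
\end{proof}

\section{Final absorption lemma}\label{sec:absorb}
\subsection{Construction of the absorber}
\begin{proof}[Proof of Lemma~\ref{lem:absorb}]
For each absorbable $\cT$ we construct a subsystem $\cA_\cT$ of $\cS-\cS[W,C']$, of size bounded in terms of $L$, such that both $\cA_\cT$ and $\cA_\cT\cup\cT$ have factorizations. These subsystems will be disjoint, and $\cA$ is their union. Call a vertex \emph{fresh} if it lies outside $W$ and has not been chosen before.

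We use two gadgets. Each consists of some edges and some \emph{inner} slots at fresh vertices. Its edges can be coloured in two ways, both using all inner slots.

A \emph{swap} $\mathrm{Sw}(u,v;a,b)$ is defined for distinct $u,v\in V_a\cap V_b$ in the same part. It is a $u$--$v$ switcher whose interior $J\subseteq V_a\cap V_b$ is fresh, with inner slots $J\times\{a,b\}$. We colour one of its matchings $a$ and the other $b$. Besides the inner slots, this uses either $(u,a),(v,b)$ or $(u,b),(v,a)$.

A \emph{fake edge} $\mathrm F(Z;a,b)$ is defined for an $I$-set $Z\subseteq V_a\cap V_b$. Take a fresh edge $f\subseteq V_a\cap V_b$ with $\ii(f)=\ii(Z)$, pair each $z\in Z$ with a vertex $z'\in f$ in the same part, and add the swaps $\mathrm{Sw}(z,z';a,b)$. The slots $f\times\{a,b\}$ are also inner. If $f$ is coloured $a$, the swaps can use $f\times\{b\}$ and $Z\times\{a\}$, and symmetrically with $a,b$ exchanged. So besides its inner slots, the gadget uses either $Z\times\{a\}$ or $Z\times\{b\}$. We say that it is \emph{set to} $a$ or $b$. Both gadgets can always be found, since the fresh vertices of $V_a\cap V_b$ include all but $4\delta n$ vertices.

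Let $E$ be the edge set of $\cT$. Partition the vertex set of each colour of $\cT$ into $I$-sets. Let $E'$ be the multiset of all these $I$-sets, regarded as disjoint from $E$, and let $c(e')$ be the colour from which $e'\in E'$ came. Choose distinct new colours outside $C'$: one colour $b$, and for each $e\in E\cup E'$ a colour $a_e$ with $e\subseteq V_{a_e}$.

Every vertex $v$ has the same degree in $E$ and $E'$, so we can pair the members of $E$ containing $v$ with the members of $E'$ containing $v$. For each resulting triple $t=(v,e,e')$, choose a fresh vertex $v_t\in V_{a_e}\cap V_{a_{e'}}\cap V_b$ in the part of $v$. Let $X$ be the set of these vertices. For $e\in E\cup E'$, let $Z_e$ consist of the vertices $v_t$ whose triple contains $e$. Then $\ii(Z_e)=\ii(e)$, and both $(Z_e)_{e\in E}$ and $(Z_{e'})_{e'\in E'}$ partition $X$.

Let $\cA_\cT$ consist of the slots $X\times\{b\}$, the slots $(e\cup Z_e)\times\{a_e\}$ for $e\in E\cup E'$, and the gadgets in the following table. Here $e$ ranges over $E$, $e'$ over $E'$, and $t=(v,e,e')$ over the triples.
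\[
\begin{array}{l|l|l}
&\text{factorization of }\cA_\cT&\text{factorization of }\cA_\cT\cup\cT\\\hline
\mathrm{Sw}(v,v_t;a_e,a_{e'})&\text{uses }(v,a_e),(v_t,a_{e'})&\text{uses }(v,a_{e'}),(v_t,a_e)\\
\mathrm F(Z_e;a_e,b)&\text{set to }a_e&\text{set to }b\\
\mathrm F(Z_{e'};a_{e'},b)&\text{set to }b&\text{set to }a_{e'}\\
\mathrm F(e';a_{e'},c(e'))&\text{set to }a_{e'}&\text{set to }c(e')
\end{array}
\]
In the second factorization we also give each $e\in E$ the colour $a_e$. In both cases every slot is used exactly once.
\end{proof}

\subsection{Proof of the factorization lemma}
\begin{proof}[Proof of Lemma~\ref{lem:factor}]
Let $\cS=(G,(V_c)_{c\in C})$ be the system, and let $1/n\ll1/n_*\ll\xi\ll\rho\ll\mu\ll\delta$. Apply Lemma~\ref{lem:vortex}, put $\cS_i:=\cS[W_i,C_i]$, and let $\cS_{\ell+1}$ be empty. Apply Lemma~\ref{lem:absorb} with $W_\ell\subseteq W_1$ and $C_\ell\subseteq C_1$ to obtain $\cA$.

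We show by induction that for $0\le i\le\ell$, some partial colouring of $\cS-\cA$ has a divisible remainder $\cT_i$ such that $\cS_{i+1}\subseteq\cT_i\subseteq\cS_i$ and $\cT_i$ is $6\rho$-close to $\cS_i$. As $\cA$ has bounded size and has a factorization, we may take $\cT_0:=\cS-\cA$.

Given $\cT_i$ with $i<\ell$, apply Lemma~\ref{lem:cover} to the system $\cT_i-\cS_{i+2}$ on $W_i$ with colour set $C_i$, taking $W:=W_{i+1}$ and $C':=C_{i+1}$, and with $\gamma/4,4\delta$ in place of $\gamma,\delta$. Its restriction to $W$ and $C'$ is $\cS_{i+1}-\cS_{i+2}$. Both systems are $\xi$-balanced by (V1), since $\cT_i$ is divisible. The rest of (C1) and (C2) follows from (V1), (V2) and $\rho\ll\mu\ll\delta$. Condition (C3) holds since $\cT_i$ is divisible. Adding $\cS_{i+2}$ back to the remainder gives $\cT_{i+1}$.

For each $c\in C_\ell$, the vertex set $Y$ of colour $c$ in $\cT_\ell$ misses at most $3\delta n_\ell$ vertices of $W_\ell$, and $\ii(Y)\in\Lambda$. By (V1) and Lemma~\ref{lem:pm}, $G[Y]$ has a perfect matching, so $Y$ is a disjoint union of $I$-sets. Hence $\cT_\ell$ is absorbable, and a factorization of $\cA\cup\cT_\ell$ completes the colouring.
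\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:partite}]
Take $I=\{(1,\dots,1)\}$. The links of any two vertices in the same part share at least $2\delta n^{k-1}$ sets, so $G$ is $\gamma$-robust for some $\gamma=\gamma(k,\delta)>0$. Apply Lemma~\ref{lem:factor} with $V_c=V(G)$ for all $c\in[r]$.
\end{proof}

The same argument with a single part recovers the main theorem of~\cite{CGL}.

\section{Kernel lemma}\label{sec:kernel}
We split each edge into a \emph{kernel} and some \emph{petal vertices}, as in sunflower arguments. We also assign each edge a time, in such a way that a conflict at a petal vertex can be traded for conflicts at earlier times.

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
A \emph{family} is a pair $(X,\cF)$, where $\cF$ is a non-empty set of edges of one type, all containing $X$. We start with $S=\emptyset$. To \emph{create} the family $(X,\cF)$, we do the following.
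\begin{itemize}[nosep]
\item Add $X$ to $S$. Choose a set $B$ of at most $kK$ vertices outside $X$ which minimizes the number $s$ of edges of $\cF$ disjoint from $B$. These $s$ edges are \emph{active} in the family.
\item Assign every other edge of $\cF$ to one of its vertices $w\in B$. For each $w$ which receives a non-empty set $\cF_w$ of edges, create the family $(X\cup\{w\},\cF_w)$.
\end{itemize}
We begin by creating $(\emptyset,\cF)$ for the set $\cF$ of all edges of each type. Edges will gradually become \emph{settled}, and every unsettled edge is active in exactly one unprocessed family. While there are unsettled edges, we \emph{process} an unprocessed family $(X,\cF)$ with the largest value of $s$, as follows.
\begin{itemize}[nosep]
\item Add to $S$ every vertex which lies in at least $s/(kK)$ unsettled edges.
\item Settle each active edge $e$ of this family with $e\cap S=X$. Its kernel is $X(e):=X$, its other vertices are petal vertices, and its time $t(e)$ is the number of the current step.
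\item Assign each other active edge of this family to one of its vertices $w\in S\sm X$, and create the corresponding families $(X\cup\{w\},\cF_w)$.
\end{itemize}

If there are $u$ unprocessed families, then there are at most $us$ unsettled edges, so the first operation adds at most $k^2Ku$ vertices. Thus, after each step, $|S|$ and the number of families are bounded in terms of $k$, $K$ and their previous values. Also, the vector counting the unprocessed families with $|X|=0,1,\dots,k$ decreases lexicographically at each step. By K\H onig's infinity lemma, the number of steps and the final size of $S$ are bounded in terms of $k,K,T$. The procedure runs in polynomial time.

By construction, a petal vertex of $g$ was outside $S$ when $g$ was settled. Hence
\begin{equation}\label{eq:time}
\text{if a vertex of $X(e)$ is a petal vertex of $g$, then $t(g)<t(e)$.}
\end{equation}

Now take a colouring as in the statement. Consider all colourings which have the same number of edges of each type in each colour, and in which edges of the same colour have disjoint kernels. The given colouring is one of them. A \emph{conflict} is a pair of intersecting edges of the same colour, and its time is the smaller of their times. Choose such a colouring with as few conflicts as possible at the latest time, subject to this as few as possible at the previous time, and so on.

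Suppose that it has a conflict $e,e'$ with $t(e)\le t(e')$. By~\eqref{eq:time}, they meet in a petal vertex of $e$. Let $(X,\cF)$ be the family in which $e$ was settled, with parameter $s$. Let $B'$ be the set of vertices outside $X$ covered by the colour class of $e$. As $|B'|\le kK$, at least $s$ edges of $\cF$ avoid $B'$.

Call a colour \emph{blocked} if it has an edge $g$ with $t(g)\ge t(e)$ which contains a petal vertex of $e$. Each petal vertex of $e$ lies in fewer than $s/(kK)$ such edges $g$. So fewer than $s$ edges have a blocked colour, and some $f\in\cF$ avoids $B'$ and has an unblocked colour. Note that $X\subseteq X(f)$, and that the colour of $e$ is blocked. Exchange the colours of $e$ and $f$.

In its new colour, $f$ can meet an edge $g$ only in $X$. As $X(g)$ is disjoint from $X=X(e)$, we have $t(g)<t(e)$ by~\eqref{eq:time}. Now suppose that $e$ meets an edge $g$ in its new colour. If they meet in $X$, the same argument applies, since $X(g)$ is disjoint from $X(f)$. If they meet in a petal vertex of $e$, then $t(g)<t(e)$ since the colour was unblocked. So kernels within a colour remain disjoint, and all new conflicts have time less than $t(e)$. The conflict $e,e'$ has disappeared, which contradicts our choice of colouring.
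\end{proof}

\section{Proof of main theorem}\label{sec:main}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
A proper colouring is an outline colouring for every partition, so we need only find a partition for which the converse holds. Put $V:=V(G)$ and $N:=n^{k-1}$. We may assume that $n$ is large, as otherwise we take the partition into singletons. We may also assume that $r\le kN$, as otherwise $\chi'(G)\le r$ by greedy colouring. In this proof, implicit constants depend only on $k$ and $\eps$.

Let $G^\circ$ be the $r$-regular multi-hypergraph obtained from $G$ by adding $r-d_G(v)$ copies of the \emph{loop} $\{v\}$ at each vertex $v$. Edges are edges of $G^\circ$ unless stated otherwise. Any outline $r$-colouring of $(G,\cP)$ extends to the loops so that
\begin{equation}\label{eq:outline}
\sum_{e\colon\phi(e)=c}|e\cap U|=|U|\qquad\text{for all }U\in\cP\text{ and }c\in[r],
\end{equation}
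because the number of loops in $U$ equals the total slack in the $r$ inequalities for $U$.

Twice below we choose two constants, far apart in the hierarchy, such that none of a bounded list of numbers lies strictly between them. This is done by the pigeonhole principle, using consecutive terms of a fixed sequence. So all constants come from a finite set depending only on $k$ and $\eps$.

\medskip\noindent\emph{Step 1: The large parts.}
Let $t:=\lceil4/\eps\rceil$. Define a graph $\Gamma$ on $V$ in which $u$ and $v$ are adjacent if $u=v$, if both have degree at most $r/2$ in $G$, or if their links in $G$ share at least $N/t^2$ sets. By inclusion--exclusion, there are no $t$ pairwise non-adjacent vertices of degree more than $r/2$. So $\Gamma$ has no $t+1$ pairwise non-adjacent vertices.

Every non-empty $R\subseteq V$ contains a set $A$ with $|A|\ge3^{-t}|R|$ in which every vertex has more than $2|A|/3$ neighbours. Indeed, start with $A=R$, and while some vertex fails, pass to its non-neighbours in $A$. This happens at most $t$ times.

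Starting with $R_1:=V$, choose such a set $A_j\subseteq R_j$, let $U_j\supseteq A_j$ consist of the vertices of $R_j$ with at least $|A_j|/(2t)$ neighbours in $A_j$, and put $R_{j+1}:=R_j\sm U_j$. This exhausts $V$ in at most $t$ rounds, since otherwise we could greedily choose pairwise non-adjacent vertices from $A_{t+1},A_t,\dots,A_1$.

Consider the numbers $|U_j|/n$ and, for each index vector with respect to $(U_j)$, the number of edges with that vector divided by $n^k$. Choose $\eta\ll\gamma\ll\eps,1/k$ so that each of these numbers is at most $\eta^3$ or at least $\gamma$. Call an edge \emph{rare} if its index vector belongs to at most $\eta^3n^k$ edges. Let $Z$ be the set of vertices in at least $\eta r/2$ rare edges. Then $|Z|=O(\eta^2n)$. If $|U_j|\le\eta^3n$, then all edges meeting $U_j$ are rare, so $U_j\subseteq Z$. Let $V_1,\dots,V_m$ be the sets $U_j\sm Z$ with $|U_j|\ge\gamma n$.

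An edge is \emph{special} if it is rare or meets $Z$, and \emph{ordinary} otherwise. Then
\begin{equation}\label{eq:special}
\text{each vertex outside $Z$ lies in at most $\eta r$ special edges,}
\end{equation}
and there are at most $2\eta nr$ special edges. Any two vertices of $A_j$ have at least $|A_j|/3$ common neighbours. Hence
\begin{equation}\label{eq:walks}
\text{any two vertices of the same $V_i$ are joined by $\Omega(\gamma^3n^3)$ paths of length $4$ in $\Gamma-Z$.}
\end{equation}

\medskip\noindent\emph{Step 2: Types.}
For $z\in Z$ and $a\in\mathbb N_0^m$, let $d_a(z)$ count the edges $e$ such that $e\cap Z=\{z\}$ and $e\sm\{z\}$ has index vector $a$ with respect to $V_1,\dots,V_m$. There are at most $T_0:=k^t$ relevant vectors $a$. Put $\lambda:=\sqrt\eta$ and $\theta:=1/(20T_0^2)$. Call $a$ \emph{frequent} at $z$ if $d_a(z)\ge\lambda r$.

Partition $Z$ into classes $Z_1,\dots,Z_q$, placing two vertices together if they have the same frequent vectors $a$ and the same value of $\lfloor\log_{1+\theta}(d_a/r)\rfloor$ for each of them. Let $\cQ:=\{V_1,\dots,V_m,Z_1,\dots,Z_q\}$. From now on $\ii$ refers to $\cQ$, and the \emph{type} of an edge $e$ is $\ii(e)$. The number $T$ of types is at most $(\log(1/\eta))^{O(1)}$, so we may assume that $T\lambda\le\sqrt\lambda$. Let $n_a$ be the number of edges of type $a$.

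A special edge $e$ is \emph{central} at $z$ if $e\cap Z=\{z\}$ and the vector of $e\sm\{z\}$ is frequent at $z$. The other special edges are \emph{diffuse}. Whether an edge is ordinary, central or diffuse depends only on its type. Every vertex lies in $O(\lambda r)$ diffuse edges: use~\eqref{eq:special} outside $Z$, and the bound $T_0\lambda r+|Z|n^{k-2}$ in $Z$.

Choose $1/K_2\ll1/K_1\ll\eta$ so that each of the numbers $|Z_j|$ and $n_a/r$ is at most $K_1$ or at least $K_2$. A special type and its edges are \emph{light} if $n_a\le K_1r$, and \emph{heavy} otherwise. If $|Z_j|\le K_1$, then all edges meeting $Z_j$ are light. If $|Z_j|\ge K_2$, then all central edges at $Z_j$ are heavy, since $\lambda K_2>K_1$. It follows that
\begin{equation}\label{eq:low}
\text{each vertex of a heavy edge lies in $O(\lambda r)$ edges which are light or diffuse.}
\end{equation}
Let $\Lambda$ be the lattice generated by the ordinary types, and $\Lambda'$ the lattice generated by the ordinary and heavy types. Given $m+q$, there are only boundedly many possibilities for the types and for these lattices.

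\medskip\noindent\emph{Step 3: The partition $\cP$ and the light edges.}
In this step, sums of types are taken modulo $\Lambda'$. Recall that every subset of $\mathbb N_0^T$ has finitely many minimal elements (Dickson's lemma). So there is a constant $h_0\ge1$ bounding the size of every minimal non-empty multiset of light types with sum zero. Let $S_0$ be the set of vertices in at least $r/(4kh_0)$ light edges. There are at most $TK_1r$ light edges, so $|S_0|\le s_0:=4k^2h_0TK_1$. Similarly, there is a constant $h_1$ such that, whenever $g$ is a signed sum of at most $s_0+TK_1$ types, every minimal multiset of light types with sum $g$ has size at most $h_1$. Put
\[
K:=s_0+h_0+h_1+2TK_1.
\]
This is bounded in terms of $K_1$, so $K_2$ is much larger than $K$.

Apply Lemma~\ref{lem:kernel} to the light edges with this $K$ to obtain $S$. Let $\cP$ be obtained from $\cQ$ by making each vertex of $S\cup S_0$ a singleton part. Then $\cP$ has a bounded number of parts, and we have constructed it in polynomial time. From now on, suppose that $(G,\cP)$ has an outline $r$-colouring, extended to satisfy~\eqref{eq:outline}. We must show that $\chi'(G)\le r$.

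\begin{claim}\label{clm:light}
The light edges can be partitioned into matchings $L_1,\dots,L_r$, each with at most $K$ edges, such that $\ii(V)-\sum_{e\in L_c}\ii(e)\in\Lambda'$ for all $c$.
\end{claim}
\begin{proof}[Proof of Claim]
Start with the sets $L_c$ given by the outline colouring. By~\eqref{eq:outline}, they satisfy the lattice condition, and no two edges of any $L_c$ meet in $S\cup S_0$. We maintain both properties. Some $L_c$ has at most $TK_1$ edges, so $\ii(V)$ is a sum of at most $TK_1$ types modulo $\Lambda'$.

Suppose that $|L_c|>K$. At most $s_0$ edges of $L_c$ meet $S_0$. The others number more than $h_1$, and their sum is a signed sum of at most $s_0+TK_1$ types. So they include a non-empty set $J$ of at most $h_0$ edges with sum zero. At least $r/2$ colours have at most $2TK_1$ light edges. As $J$ avoids $S_0$, at most $r/4$ colours have a light edge meeting an edge of $J$. Move $J$ to a colour of the first kind which is not of the second kind. This colour then has at most $K$ light edges.

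By repeating this we achieve $|L_c|\le K$ for all $c$. Now apply the property of $S$ from Lemma~\ref{lem:kernel}.
\end{proof}

\noindent\emph{Step 4: The heavy edges.}
We first decide how many heavy edges of each type each colour should receive.

\begin{claim}\label{clm:targets}
There are integers $y_{c,a}=(1\pm\eta)n_a/r$, for $c\in[r]$ and heavy types $a$, such that $\sum_cy_{c,a}=n_a$ for all $a$, and for all $c$,
\begin{equation}\label{eq:target}
\ii(V)-\sum_{e\in L_c}\ii(e)-\sum_ay_{c,a}a\in\Lambda.
\end{equation}
\end{claim}
\begin{proof}[Proof of Claim]
Here `bounded' means bounded in terms of $K$ and $\eta$. By Claim~\ref{clm:light}, there is an integer vector $y_1$ satisfying~\eqref{eq:target} for $c=1$. The sums of the types in $L_c$ and in $L_1$ differ by a bounded element of $\Lambda'$. So we can choose solutions $y_c$ of~\eqref{eq:target} with $y_c-y_1$ bounded.

Let $\Lambda_0$ be the lattice of integer vectors $y$ with $\sum_ay_aa\in\Lambda$. The types of all edges of $G^\circ$ sum to $r\,\ii(V)$. Summing~\eqref{eq:target} over $c$ therefore shows that $(n_a)_a-\sum_cy_c\in\Lambda_0$. Express this vector in a bounded basis of $\Lambda_0$, and share each coefficient among the $r$ vectors $y_c$ as equally as possible. Then~\eqref{eq:target} still holds, the sums are correct, and the $y_c$ are at bounded distance from each other and hence from their mean. The claim follows, as $n_a/r\ge K_2$.
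\end{proof}

\begin{claim}\label{clm:diffuse}
The colouring of the light edges extends properly to the heavy diffuse edges, with $y_{c,a}$ edges of each heavy diffuse type $a$ in each colour $c$.
\end{claim}
\begin{proof}[Proof of Claim]
Rank the heavy diffuse types $1,2,\dots$ in increasing order of $n_a$, and give the light types rank $0$. The rank of a conflict is the larger rank of its two edges. Among all extensions with the right counts, take one with as few conflicts of rank $1$ as possible, subject to this as few of rank $2$, and so on.

Suppose that there is a conflict. Let $e$ be its edge of larger rank, with type $a$ and colour $c$. Colour $c$ has $O(Tn_a/r)$ edges of rank at most that of $a$, and these meet $O(T\lambda n_a)$ edges of type $a$. By~\eqref{eq:low}, $O(\lambda r)$ colours appear on edges meeting $e$, and these colours contain $O(\lambda n_a)$ edges of type $a$. As $T\lambda\le\sqrt\lambda$, some edge $f$ of type $a$ lies in neither collection. Exchanging the colours of $e$ and $f$ removes our conflict and creates only conflicts of larger rank, a contradiction.
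\end{proof}

\begin{claim}\label{clm:central}
The colouring extends properly to all special edges, with $y_{c,a}$ edges of each heavy type $a$ in each colour $c$.
\end{claim}
\begin{proof}[Proof of Claim]
Fix a class $Z_j$ with $|Z_j|\ge K_2$, and let $F$ be the set of central types at $Z_j$. For $a\in F$, we now write $d_a(z)$ for the number of edges of type $a$ at $z\in Z_j$, and put $p_a:=n_a/(r|Z_j|)$. Then $p_a\ge\lambda$, $d_a(z)=(1\pm\theta)p_ar$ and $\sum_{a\in F}p_a=1-O(\lambda)$.

Call $(z,c)\in Z_j\times[r]$ \emph{free} if $z$ is not yet covered in colour $c$. There are $\sum_{a\in F}d_a(z)$ free pairs at each $z$. The $Z_j$-coordinate vanishes on $\Lambda$, so by~\eqref{eq:target} there are $\sum_{a\in F}y_{c,a}$ free pairs of each colour $c$. We shall label the free pairs by elements of $F$ so that each $a$ occurs $y_{c,a}$ times in colour $c$ and $d_a(z)$ times at $z$.

Independently for each colour, choose a uniformly random labelling with the right counts for that colour. By Chernoff's inequality, w.h.p.\ each $a$ occurs $d_a(z)\pm2\theta p_ar$ times at each $z$. Also w.h.p., for all $z\ne z'$ and $a\ne b$, there are at least $p_ap_br/2$ colours in which $z$ has label $a$ and $z'$ has label $b$.

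Let $b$ maximize $p_b$, so that $p_b\ge1/(2T_0)$. We correct the other labels $a$ in increasing order of $p_a$. If $a$ occurs too often at $z$, then it occurs too rarely at some $z'$. Choose a colour in which $z$ has label $a$ and $z'$ has label $b$, and exchange these labels. Such a colour exists, since $z$ and $z'$ have so far taken part in at most $4T_0\theta p_ar<p_ap_br/2$ exchanges. Once all labels other than $b$ have the right counts at every vertex, so does $b$.

Do this for every class with $|Z_j|\ge K_2$. Then, for each $z$ and $a$ in turn, we match the $d_a(z)\ge\lambda r$ edges of type $a$ at $z$ with the colours in which $z$ has label $a$. We may match $e$ with $c$ if $e\sm\{z\}$ is not yet covered in colour $c$. By~\eqref{eq:special}, each edge is incompatible with at most $k\eta r$ colours. Each colour has at most $K+\sum_ay_{c,a}=O(\eta n)$ special edges, so it is incompatible with $O(\eta r)$ edges at $z$. Since $\eta=\lambda^2$, Hall's theorem gives the required matching.
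\end{proof}

\noindent\emph{Step 5: The ordinary edges.}
Let $Y_c$ be the set of vertices not covered in colour $c$. Then $Y_c\subseteq V\sm Z$ and $|V\sm Y_c|=O(\eta n)$, and $\ii(Y_c)\in\Lambda$ by~\eqref{eq:target}. The number of sets $Y_c$ containing a vertex $v\notin Z$ equals the number of ordinary edges at $v$, which is at least $(1-\eta)r$. To apply Lemma~\ref{lem:factor}, it remains to turn the ordinary loops into edges of size $k$.

Add a new part $W$ of $4kn$ vertices, so that $r\le\binom{|W|-1}{k-1}/3$. If $v$ has $\ell(v)$ ordinary loops, replace them by the edges $\{v\}\cup S'$ for a uniformly random collection of $\ell(v)$ distinct $(k-1)$-sets $S'\subseteq W$, chosen independently for each $v$. W.h.p.\ every vertex of $W$ lies in $D\pm o(N)$ of these edges, for some $D\le r/4$. Also w.h.p., any two vertices with at least $r/3$ ordinary loops acquire $\Omega(N)$ common link sets.

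Write each $\ii(Y_c)$ as an integer combination of ordinary types, and let $s_c$ be the sum of the coefficients of the loop types. Choose $W_c\subseteq W$ with $|W_c|\equiv(k-1)s_c\pmod k$ by omitting at most $k-1$ vertices. We spread the omissions evenly, so that each vertex is omitted $o(N)$ times. For $w\in W$, let $D(w)$ be the number of sets $W_c$ containing $w$ minus the number of new edges at $w$. Then $D(w)=r-D\pm o(N)$. Modulo $k$ we have $\sum_cs_c\equiv\sum_c|Y_c|\equiv\sum_v\ell(v)$, so $k$ divides $\sum_wD(w)$.

We now place a $k$-graph on $W$ with degrees exactly $D(w)$, in which any two vertices have $\Omega(N)$ common link sets. Start with a uniformly random $k$-graph with $\sum_wD(w)/k$ edges. Its density is bounded away from $0$ and $1$. So w.h.p.\ its degrees are correct up to $o(N)$, and for any $w\ne w'$ there are $\Omega(N)$ sets in both links and $\Omega(N)$ sets in the link of $w$ only. While some $w$ has too large a degree, some $w'$ has too small a degree, and we replace an edge $S'\cup\{w\}$ by a non-edge $S'\cup\{w'\}$. Only $o(n^k)$ replacements are needed. By choosing $S'$ to avoid the $o(n)$ vertices which have been affected most often, we alter only $o(N)$ edges at each vertex.

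Let $G^+$ be the $k$-graph on $(V\sm Z)\cup W$ consisting of the ordinary edges of $G$ and all the new edges. Give it the parts $V_1,\dots,V_m,W$, and let $I$ be the set of index vectors of its edges. Each vector in $I$ belongs to $\Omega(\gamma n^k)$ edges. By~\eqref{eq:special} and the choice of the new edges, any two vertices adjacent in $\Gamma-Z$ have $\Omega(N)$ common link sets in $G^+$. The same holds for any two vertices of $W$. By~\eqref{eq:walks}, $G^+$ is therefore $\gamma^4$-robust.

The system $(G^+,(Y_c\cup W_c)_{c\in[r]})$ is thus $(\gamma^4,O(\eta))$-dense. It is divisible: degrees and slot counts agree by construction, and the choice of $|W_c|$ places the index vector of $Y_c\cup W_c$ in the lattice generated by $I$. By Lemma~\ref{lem:factor}, it has a factorization. This colours the ordinary edges of $G$ so that those of colour $c$ form a matching inside $Y_c$. Together with the special edges, we obtain a proper $r$-edge-colouring of $G$.
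\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:algorithm}]
For each $r$ with $\Delta(G)\le r\le k\Delta(G)$, compute the partition $\cP$ from Theorem~\ref{thm:main}. The edges have a bounded number $T$ of index vectors with respect to $\cP$. A colour class of an outline colouring is described by its vector of counts in $\{0,\dots,n\}^T$, and we can list the vectors which satisfy the inequalities for $\cP$. An outline colouring exists if and only if the count vector of $G$ is a sum of $r$ listed vectors. This can be decided by dynamic programming, since all relevant partial sums lie in $\{0,\dots,n^k\}^T$. The least $r$ with a positive answer is $\chi'(G)$.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}
We have reduced the chromatic index of a dense $k$-graph to a counting problem of bounded dimension. Our bound on $M$ is enormous, and so is the exponent in Corollary~\ref{cor:algorithm}. The algorithm returns the value of $\chi'(G)$, and we have not attempted to make the construction of the colouring algorithmic.

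\begin{problem}
For fixed $k$, how quickly must $M$ grow as $\eps\to0$? Can $\chi'(G)$ be computed in time $f(k,\eps)n^{O(k)}$ when $\Delta(G)\ge\eps n^{k-1}$?
\end{problem}

By Holyer's theorem, some lower bound on the maximum degree is needed in Corollary~\ref{cor:algorithm} unless $\mathrm P=\mathrm{NP}$.

\begin{problem}
For fixed $k$, how small can $\Delta(G)/n^{k-1}$ be, as a function of $n$, before computing $\chi'(G)$ becomes hard?
\end{problem}

Finally, our proof uses that all colours are interchangeable, so it does not apply to list colouring.

\begin{problem}
Does the list chromatic index equal the chromatic index for every sufficiently large $k$-graph with $\Delta(G)\ge\eps n^{k-1}$?
\end{problem}

\section*{Statement of AI use}
This paper, including its proofs, was produced by an AI system. It has not been checked independently.

\end{document}
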